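\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Kb}{\overline K}
\newcommand{\an}{^{\rm an}}
\newcommand{\HH}{\mathcal H}
\newcommand{\YY}{\mathcal Y}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\newenvironment{proof}[1][Proof]{\par\noindent{\em #1:} }{\hfill$\Box$\par\medskip}

\begin{document}
\title{On the $p$-adic section conjecture\\ for solvable quotients}
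\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective curve over a finite extension $K$ of $\Q_p$. For any quotient $\Pi$ of $G_{K(X)}$ lying over $G_K$, one may ask whether every section of $\Pi\to G_K$ comes from a rational point. This is so for $G_{K(X)}$ itself (Koenigsmann) and, in genus $>1$, for $\pi_1(X)$ (OpenAI). Pop's theorem on small quotients concerns sections which lift to a larger quotient.

We give a positive answer, with no lifting hypothesis, for a quotient of $\pi_1(X)$ whose geometric part involves two primes and is solvable of derived length at most $8$. We do the same for the geometrically pro-$p$ metabelian quotient of $G_{K(X)}$, where the derived length is optimal.

For the geometrically $m$-step solvable quotient of $\pi_1(X)$ with $m\ge7$, we determine exactly how much lifting is needed: one step suffices, and it cannot be omitted. For $m\le3$ one step does not suffice.
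\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Towers over a curve}
Throughout, $K$ is a finite extension of $\Q_p$ with absolute Galois group $G$, and $X$ is a smooth projective geometrically connected curve over $K$ with function field $F$. A {\bf tower} is a Galois extension $M/F$ containing $\Kb$. It gives an exact sequence
$$1\longrightarrow\Delta_M\longrightarrow\Pi_M=\Gal(M/F)\longrightarrow G\longrightarrow1 .$$
A {\bf section for $M$} is a continuous splitting of this sequence. A {\bf cover in $M$} is the smooth projective $\Kb$-curve attached to a finite subextension of $M/\Kb(X)$.

For a set $S$ of primes, let $M[S]$ be the maximal unramified abelian pro-$S$ extension of $M$. It is generated by the abelian \'etale $S$-covers of the covers $Y$ in $M$. It is again a tower, and
\begin{equation}\label{layer}
\Gal(M[S]/M)=\varprojlim_Y\ \prod_{q\in S}T_q\Jac Y .
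\end{equation}
We write $M[q]$ for $M[\{q\}]$.

Fix a prime $\ell\ne p$ and a set of primes $\Sigma\supseteq\{p,\ell\}$. Put
$$M_0=\Kb(X),\qquad M_{m+1}=M_m[\Sigma],\qquad \Pi_m=\Pi_{M_m}.$$
Thus $\Pi_m$ is the geometrically $m$-step solvable pro-$\Sigma$ quotient of $\pi_1(X)$. Covers in $M_m$ are said to be of {\bf level $m$}.

\subsection{The section property}
\begin{definition}
A section for $M$ is {\bf geometric} if its image lies in a decomposition group of a point of $X(K)$. The {\bf section property} {\bf SP}$(M)$ says that all sections for $M$ are geometric.
\end{definition}

Koenigsmann proved {\bf SP}$(M)$ for the algebraic closure of $F$ ([Ko]). Pop sharpened this: if $\mu_p\subseteq K$, a section of the $\Z/p$-abelian quotient of $G_F$ is geometric provided that it lifts to the $\Z/p$-metabelian quotient ([Po]).

In genus $>1$, Pop and Stix showed that every section of $\pi_1(X)$ fixes a valuation ([PS]). A recent preprint of OpenAI proves the section property for $\pi_1(X)$ ([OA1], see also [OA2]). It uses the resolution of nonsingularities of Mochizuki and Tsujimura ([MT]) to identify the decomposition groups of rank one valuations in $\pi_1(X)$ with those in $G_F$, and then applies [PS] and [Ko].

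For smaller quotients of $\pi_1(X)$ there are counterexamples. Hoshi found them for the geometrically pro-$p$ quotient ([Ho]), and Sa\"{\i}di for the geometrically metabelian one ([Sa2]).

\subsection{The section property for solvable quotients}
\begin{theorem}\label{main}
Let $X$ have genus $>1$, and let $M$ be any tower containing $M_6$. Then {\bf SP}$(M[\ell][\ell])$ holds, and each section belongs to exactly one point of $X(K)$.
\end{theorem}

For $M=\overline F$ this is the theorem of [Ko], and for the maximal unramified tower it is the theorem of [OA1]. For $\Sigma=\{p,\ell\}$ and $M=M_6$ it gives a quotient $\Pi$ of $\pi_1(X)$, geometrically pro-$\{p,\ell\}$ and solvable of derived length at most $8$, such that
$$X(K)\longrightarrow\{\text{sections of }\Pi\to G\}/\text{conjugacy}$$
is {\em bijective}. To our knowledge, no solvable quotient with this property was known. The quotients $\Pi_m$ themselves behave differently.

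\begin{theorem}\label{step}
Let $X$ have genus $>1$ and let $m\ge7$.
\begin{enumerate}
\item A section of $\Pi_m$ is geometric if and only if it lifts to $\Pi_{m+1}$.
\item If $X(K)\ne\emptyset$, then $\Pi_m$ has non-geometric sections.
\end{enumerate}
\end{theorem}

When ramification is allowed, one prime and two steps are enough.

\begin{theorem}\label{bir}
Let $X$ have any genus. The maximal pro-$p$ metabelian extension of any tower has the section property. In particular, every section of the geometrically pro-$p$ metabelian quotient of $G_F$ is geometric.
\end{theorem}

Here the metabelian section itself is geometric, and not only its abelianization.

\begin{remark}\rm
\begin{enumerate}
\item Theorem \ref{bir} is false with `abelian' in place of `metabelian' (Remark \ref{abelian}).
\item One would like Theorem \ref{step}.1 for all $m$, but it is false for $m\le3$ (Proposition \ref{small}). We have not decided the cases $m=4,5,6$. Nor do we know the least derived length which can replace $8$.
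\item The proofs use Pop's theorem, but not the results of [MT], [PS] or [OA1]. We do borrow ideas from these papers, and say where. In particular, the plan of Proposition \ref{rigid} is that of [OA1]. Proposition \ref{unique} and Section \ref{coh} are what remove the lifting hypothesis.
\end{enumerate}
\end{remark}

\section{$p$-adic curves}
\subsection{The space of a tower}
Let $C$ be the completion of $\Kb$, and $k$ its residue field. For a cover $Y$ let $Y\an$ be the Berkovich space of $Y_C$. We freely use GAGA, the foundations in [Be], and the description of $Y\an$ by semistable models and skeleta ([BPR]). The completed residue field of a point $\xi$ is $\HH(\xi)$. A point of type 2 has a residue curve over $k$, whose closed points are the tangent directions, and whose genus is called the genus of the point. A point above a point of positive genus has positive genus.

Put $T_M=\varprojlim Y\an$, the limit over the covers in $M$, and $T_m=T_{M_m}$. Covers whose function field is Galois over $F$ will be called {\bf invariant}. They are cofinal, so $\Pi_M$ acts on the compact space $T_M$. The fibres of $T_M\to X\an$ are the $\Delta_M$-orbits. The type of a point of $T_M$ is that of its image.

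When a section $s$ is given, $G$ acts on $T_M$ through $s$. Since $C^G=K$, {\em the section is geometric if and only if $G$ fixes a point of type 1}. A {\bf neighbourhood} of $s$ is the smooth projective $K$-curve attached to a finite subextension of $M^{s(G)}/F$. Neighbourhoods are geometrically connected, and over $\Kb$ they are cofinal among the covers in $M$.

A {\bf $q$-element} of $G$ is a topological generator of a non-trivial procyclic pro-$q$ subgroup. As $G$ is torsion free, such a subgroup is isomorphic to $\Z_q$.

\begin{observation}\label{obs}
Let $s$ be a section for $M$.
\begin{enumerate}
\item The stabilizer in $G$ of a non-zero element of $\Gal(M[q]/M)$ has index divisible by $q^\infty$.
\item Suppose $s$ fixes a point $\tilde x$ of type 1. Then $s$ has a geometric lift to $M[S]$. An arbitrary lift fixes a point above $\tilde x$ as soon as, for each $q\in S$, some $q$-Sylow subgroup of $G$ does.
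\end{enumerate}
\end{observation}
\begin{proof}
1. A semi-abelian variety has finite torsion over every finite extension of $K$. So a non-zero vector of its $q$-adic Tate module has infinite orbit, and $G$ acts on this module through a virtually pro-$q$ group. Now use (\ref{layer}).

2. The fibre above $\tilde x$ is a torsor under $A=\Gal(M[S]/M)$. The stabilizer of one of its points in the preimage of $s(G)$ is a geometric lift. For any lift, the fibre defines a class in $H^1(G,A)$. Its $q$-component is detected on a $q$-Sylow subgroup.
\end{proof}

\subsection{Facts}
For a field $E\supseteq\mu_p$ let $E'$ be its maximal abelian extension of exponent $p$, and put $E''=(E')'$.

\begin{fact}[{[Po], Theorem A}]\label{pop}
Let $\mu_p\subseteq K$, and let $\sigma$ be a section of $\Gal(F''/F)\to\Gal(K''/K)$. Then the image of $\sigma$ in $\Gal(F'/F)$ lies in the decomposition group of a point $x\in X(K)$.
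\end{fact}

It follows that {\em this image does not lie in the decomposition group of an absolute value $w$ of $F$ extending that of $K$}. Indeed, by weak approximation each $f\in F^\times$ is a product of two elements which are $p$-th powers locally at $x$ and at $w$ respectively. So the two decomposition groups meet trivially, whereas the image is isomorphic to $\Gal(K'/K)\ne1$.

\begin{fact}[{Roquette, Lichtenbaum; see [Li]}]\label{li}
Let $Y/K$ be a smooth projective geometrically connected curve of genus $g$. Let $I$ be its index, the gcd of the degrees of its closed points. Let $P$ be its period, the order of $\Pic^1_Y$ in $H^1(K,\Jac Y)$.
\begin{enumerate}
\item The kernel of $\Br K\to\Br Y$ has order $I$.
\item A class in $\Br Y$ which vanishes at all closed points is zero.
\item $P$ divides $g-1$, and $I\in\{P,2P\}$. If $(g-1)/P$ is even, then $I=P$.
\end{enumerate}
\end{fact}

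\begin{fact}[{[Ra], \S4}]\label{ray}
Let $R$ be a smooth projective curve over $k$ of genus $g\ge1$. There is a divisor $\Theta\ni0$ on $\Jac R$ such that Frobenius $H^1(R,L)\to H^1(R,L^p)$ is bijective for all $L\notin\Theta$.
\end{fact}

The divisor $\Theta$ contains only $O(N^{2g-2})$ points killed by $N$. To see this, intersect it with the pullbacks under $[N]$ of $g-1$ general hyperplane sections through $0$.

Let $\theta$ be a $\mu_N$-torsor defined at a point $\eta$ of type 2. It is given there by some $u\in\HH(\eta)$ with $|u|=1$. For a tangent direction $b$ at $\eta$, let $\res_b\theta\in\Z/N$ be the order at $b$ of the reduction of $u$. By the formula for the divisor of a norm, the residue of a corestriction at $b$ is the sum of the residues at the directions above $b$. The following is standard.

\begin{lemma}\label{cycle}
Let $\Gamma$ be a skeleton of a cover $Z$, and $\gamma$ a $1$-cycle on $\Gamma$ with coefficients in $\Z/N$. There is a class in $H^1(Z,\mu_N)$ whose residues are given by $\gamma$ along $\Gamma$ and are zero in the directions leaving $\Gamma$.
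\end{lemma}
\begin{proof}
After subdividing, choose a continuous piecewise affine function $\varphi$ on $\Gamma$ with integer slopes congruent to $\gamma$. Its divisor has the form $Nd$. By [BR], retraction maps $\Jac Z(C)$ onto the group of classes of degree $0$ divisors on $\Gamma$ supported at points of type 2. The kernel is the group of integral points of a semi-abelian model, so it is divisible. Hence the class of $d$ lifts to an $N$-torsion class $[D]$, say $ND=\operatorname{div}u$. By the slope formula, $-\log|u|$ has the same slopes modulo $N$ as $\varphi$. Take the Kummer torsor of $u$.
\end{proof}

\section{Local roots in solvable \'etale covers}
In this section $X$ has genus $>1$. All statements are geometric, so we may enlarge $K$.

\subsection{Resolution of nonsingularities in three steps}
Without the bound on the level, the next result is due to Mochizuki and Tsujimura ([MT]). The use of $\mu_{p^n}$-torsors near a zero of a differential is Lepage's ([Le]). The use of ordinary covers follows Tamagawa ([Ta]) and [MT].

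\begin{proposition}\label{rns}
Every non-empty open set $U\subseteq X\an$ contains the image of a point of positive genus on a cover of level $3$.
\end{proposition}
\begin{proof}
{\bf Step 1:} {\em Some cover $Y$ of level $1$ has singular stable reduction.} We may assume that $X$ has good reduction. The special fibre has $p$-rank less than $2g_X$, so there is an \'etale $\Z/p$-cover $Y$ which does not come from the special fibre. Suppose $Y$ had good reduction. Then $\Z/p$ would act faithfully on its special fibre, so the map of special fibres would be separable, and \'etale by the Hurwitz formula. This contradicts the choice of $Y$.

{\bf Step 2:} {\em An ordinary abelian variety of large toric rank.} Enlarge $K$ so that $Y$ has a split stable model and a rational point $z$ above $U$. Let $Y_k$ be the special fibre, with normalized components $R_v$. Let $\nu\ge1$ be the number of nodes, and $\nu_0$ the number of $R_v$ of genus $0$. Stability gives $2\nu\ge3\nu_0$, so $\nu>\nu_0$.

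Let $N$ be a large power of $\ell$. The module $H^1(Y_k,\Z/N)$ is free of a fixed rank $\rho\ge2$. The maximal abelian \'etale cover of $Y_k$ of exponent $N$ lifts to the stable model. Let $Z\to Y$ be its generic fibre and $A$ its group, and give $Z$ the $K$-structure for which a point $z'$ above $z$ is rational.

A character $\chi$ of $A$ gives torsion line bundles $L_{\chi,v}$ on the $R_v$. Call $\chi$ {\em good} if $L_{\chi,v}^j\notin\Theta_v$ for all $j$ prime to $\ell$ and all $R_v$ of positive genus, with $\Theta_v$ as in Fact \ref{ray}. The map $\chi\mapsto L_{\chi,v}$ is onto $\Jac(R_v)[N]$. So the proportion of characters which are not good is $O(N\cdot N^{-2})$, and at least $N^2/2$ are good.

The good characters define an idempotent of $\Z[1/\ell][A]$. Let $B$ be the corresponding quotient of $\Jac Z$. It has semistable reduction. Frobenius is bijective on the sum of the $H^1(R_v,L_{\chi,v})$ over all $v$ and all good $\chi$. So the abelian part of the reduction of $B$ is ordinary. In the chain complex of the dual graph of $Z$, a good character occurs $\nu$ times in degree $1$ and $\nu_0$ times in degree $0$. Hence $B$ has toric rank $r\ge N^2/2$.

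Frobenius acts on $A$, and on the fibre over each node, by the reductions modulo $N$ of fixed affine automorphisms of $\Z_\ell^\rho$. These reductions have order $O(N)$. So $B$ is defined, with split torus, over a field $K_N$ of degree $O(N)$ over $\Q_p$.

{\bf Step 3:} {\em A differential with a suitable zero.} The formal group $\widehat B$ is of multiplicative type. Its character module is an unramified Galois module with a trivial quotient of rank $r$. For a procyclic group, invariants and coinvariants have the same rank. So the characters $\lambda:\widehat B\to\widehat{\mathbf G}_m$ defined over $K_N$ form a $\Z_p$-module of rank at least $r$.

Map $Z$ to $B$ with $z'\mapsto0$. The invariant forms $d\lambda/\lambda$ pull back to regular forms on $Z_{K_N}$, and span a $\Q_p$-space of dimension at least $r$. Filter this space by the order of vanishing at $z'$. Each graded piece embeds in $K_N$. So at least $cN$ different orders occur, for some $c>0$ independent of $N$. All of them are at most $2g_Z-2=O(N^\rho)$, so only $O(\log N)$ have the form $p^i-1$. For large $N$ we thus find $\lambda$ such that $e=1+\ord_{z'}(d\lambda/\lambda)$ is not a power of $p$.

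{\bf Step 4:} The character $\lambda$ gives a map $T_p\widehat B\to\Z_p(1)$. Extend it to $T_pB$, of which $T_p\widehat B$ is a direct summand. We obtain $\mu_{p^n}$-torsors on $B_{\Kb}$, given near the origin by $y^{p^n}=\lambda$. The components of their pullbacks to $Z$ have level $3$.

On a small disc around $z'$ lying above $U$, choose a coordinate $t$ with $\lambda=\exp(t^e)$. Let $\pi^{p-1}=-p$, and rescale $t$ to a coordinate $u$ with $t^e/p^{n-1}=\pi^pu^e$. For large $n$ the disc $|u|\le1$ lies in our disc. Over it, the torsor contains the cover $y^p=\exp(\pi^pu^e)$. With $y=1+\pi w$, this equation reduces to $w^p-w=u^e$. That curve has positive genus because $e$ is not a power of $p$.
\end{proof}

\subsection{Extracting roots}
We next create cycles by $\ell$-covers, as in [OA2], and use the torsors attached to cycles on long annuli, as in [OA1]. A corestriction lets us do this at the cost of only two further levels.

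\begin{lemma}\label{sigma}
Let $V\subseteq X\an$ be a finite non-empty set of images of points of positive genus on covers of level $3$. Let $W$ be a cover of level $j\ge4$. There are a Galois cover $Z\to W$ of level $j$ and $\sigma\in\Gal(Z/W)$ such that $\sigma$ fixes each point above $V$, and stabilizes no component of the complement of these points.
\end{lemma}
\begin{proof}
Choose a Galois cover $X_3$ of level $3$ on which all points above $V$ have positive genus. Enlarge $W$ so that it is Galois over $X_3$, and let $\ell^b>\deg(W/X_3)$.

Take a semistable model of $X_3$ with smooth components. Choose a connected \'etale $\Z/\ell^b$-torsor on each component above $V$, and the trivial torsor on the union of the other components. Glue at the nodes and lift. The resulting cover $X_4\to X_3$ has a single point over each point above $V$. It splits over every component of the complement of those points.

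Let $Z$ be the compositum of $W$ and $X_4$. Then $\Gal(Z/W)$ embeds in $\Gal(X_4/X_3)=\Z/\ell^b$. The stabilizer in $\Gal(Z/X_3)$ of a point above $V$ has order at least $\ell^b$, so it meets $\Gal(Z/W)$ non-trivially. Hence an element $\sigma\in\Gal(Z/W)$ of order $\ell$ exists and fixes all these points. It stabilizes no component of their complement, since this already holds on $X_4$.
\end{proof}

\begin{proposition}\label{roots}
Let $W$ be a cover of level $j\ge4$, let $f\in\Kb(W)^\times$, and let $N$ be a product of primes in $\Sigma$. Let $S_0\subseteq X(\Kb)$ be the image of the set of points where $N\nmid\ord f$, and let $\Omega\subseteq X\an\setminus S_0$ be compact. Then on some cover $W'\to W$ of level $j+1$, the function $f$ has a meromorphic $N$-th root on an open set containing the whole preimage of $\Omega$.
\end{proposition}
\begin{proof}
If $S_0=\emptyset$, the Kummer cover of $f$ is \'etale. Otherwise choose disjoint closed discs around the points of $S_0$ which avoid $\Omega$ and split in $W$. Their preimages are discs $|t_z|\le1$ around the points $z$ of $W$ above $S_0$, with coordinates pulled back from $X$.

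Fix $\varepsilon\in|C^\times|$, small in terms of $N$. Put $D_z=\{|t_z|<\varepsilon^2\}$ and $E=W\an\setminus\bigcup D_z$. Let $b_z$ be the direction pointing into $D_z$ at its boundary point. By Proposition \ref{rns}, choose $V$ to consist of one point in the image of each $D_z$. Take $Z$ and $\sigma$ from Lemma \ref{sigma}, and let $E_1$ be a component of the preimage of $E$ in $Z\an$. It contains no point above $V$, so $E_1\cap\sigma E_1=\emptyset$.

Fix a base point of type 2 in $E_1$. For each $z$ choose a path $\gamma_z$ which starts there, runs inside $E_1$, then enters the preimage of $D_z$, and stays in it until it ends above $V$. This is possible because $E_1$ maps onto $E$, and every component above $D_z$ maps onto $D_z$. The integers $n_z=\ord_zf$ have sum zero modulo $N$, and $\sigma$ fixes the end points of the paths. So
$$\gamma=\sum_z n_z(\gamma_z-\sigma\gamma_z)$$
is a cycle modulo $N$ on a skeleton containing the paths. The paths $\sigma\gamma_z$ do not meet $E_1$. Hence the flow of $\gamma$ out of $E_1$ through the directions above $b_z$ is $n_z$.

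Let $\theta\in H^1(Z,\mu_N)$ have residues $\gamma$ (Lemma \ref{cycle}). Then
$$\delta=[f]-\operatorname{cor}_{E_1/E}\theta\in H^1(E,\mu_N)$$
has residue $0$ at each $b_z$. On the annulus $\varepsilon^2\le|t_z|\le1$, whose Picard group is trivial, $\delta$ is therefore the class of a unit $1+h$, where $h$ is a Laurent series of norm $<1$ without constant term. On the circle $|t_z|=\varepsilon$ we have $|h|\le\varepsilon$. So $\delta$ is trivial on a thin annulus around this circle. Glue along these thin annuli with trivial torsors on the inner discs. By GAGA we get $\delta'\in H^1(W,\mu_N)$ which agrees with $\delta$ outside the discs $|t_z|\le1$.

Let $W'\to W$ be a Galois cover of level $j+1$ which dominates $Z$ and trivializes $\theta$ and $\delta'$. On each component of the preimage of $E$ in $W'$, the corestriction becomes a sum of conjugates of $\theta$, so it vanishes. Thus $[f]$ vanishes above the complement of the discs $|t_z|\le1$.
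\end{proof}

\section{Fixed points of sections}
\subsection{Uniqueness}
\begin{lemma}\label{kummer}
Let $g\in G$ be a $q$-element fixing $\sqrt{-1}$ and two distinct points $\xi,\xi'\in X\an$. There is a $g$-invariant $f\in\Kb(X)^\times$ with the following properties.
\begin{enumerate}
\item $q\mid\ord_zf$ for all $z\in X(\Kb)$ fixed by $g$.
\item $f$ has non-zero $q$-th roots in $\HH(\xi)$ and in $\HH(\xi')$. The element $g$ moves the roots in one of these fields and fixes those in the other.
\end{enumerate}
\end{lemma}
\begin{proof}
The fixed field $L\subseteq\Kb$ of $g$ has absolute Galois group $\Z_q$ and contains $\mu_q$. Choose $a\in L$ which is not a $q$-th power. The points $\xi,\xi'$ are distinct $G_L$-orbits, so they give distinct seminorms on the ring of an affine open subset of $X_L$. Hence, say, $|h(\xi)|<|h(\xi')|$ for some $h$ in this ring. After taking a power and rescaling, $|h(\xi)|$ is very small and $|h(\xi')|$ is very large.

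Put $f=a-h^q$. Its zeros are not $L$-rational, and its poles have order divisible by $q$. Its roots are $a^{1/q}(1-h^q/a)^{1/q}$ at $\xi$, and $(-1)^{1/q}h(1-a/h^q)^{1/q}$ at $\xi'$. The binomial series are $g$-invariant, and $(-1)^{1/q}\in L$.
\end{proof}

The condition on $\sqrt{-1}$ is harmless below, since we can replace $g$ by $g^2$.

\begin{proposition}\label{unique}
Let $X$ have genus $>1$, let $M\supseteq M_5$ and $q\in\Sigma$, and let $s$ be a section for $M[q]$. Then all fixed points in $T_{M[q]}$ of a given $q$-element $g$ have the same image in $T_M$.
\end{proposition}
\begin{proof}
Let $\tau,\tau'\in T_M$ be the images of two fixed points. We first show, by the classical argument of Smith theory, that they lie in a connected set of fixed points.

Let $Y$ be an invariant cover in $M$, and $\Gamma$ a $g$-stable skeleton. Subdivide it so that the retractions $u,u'$ of $\tau,\tau'$ are vertices. The covering $\Gamma'\to\Gamma$ with group $H_1(\Gamma,\mathbf F_q)$ comes from an invariant cover in $M[q]$. So $u$ and $u'$ have $g$-fixed lifts to $\Gamma'$. A path between these lifts projects to a chain $c\in C_1(\Gamma,\mathbf F_q)$ which does not depend on the path. Hence $c$ is $g$-invariant, and $\partial c=u'-u$.

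Let $\Phi$ be the component of $u$ in the subgraph of pointwise fixed vertices and edges. The edges with exactly one end in $\Phi$ fall into $g$-orbits of length divisible by $q$. So the coefficients of $\partial c$ on $\Phi$ add up to zero, which forces $u'\in\Phi$.

An inverse limit of compact connected spaces is connected. Passing to the limit over $\Gamma$, and then over $Y$, we obtain a compact connected set $\Lambda\subseteq T_M$ which contains $\tau,\tau'$ and is fixed pointwise by $g$.

Suppose $\tau\ne\tau'$. The fibres of $T_M\to X\an$ are totally disconnected, so the image $\Omega$ of $\Lambda$ contains two points $\xi\ne\xi'$. Take $f$ from Lemma \ref{kummer}. By property 1, Proposition \ref{roots} applies with $W=X_{\Kb}$ and $N=q$. So $f$ has a meromorphic $q$-th root $\phi$ near the image of $\Lambda$ in an invariant cover of level $5$. The quotient $g(\phi)/\phi$ is a locally constant root of unity, hence constant on this connected image. This contradicts property 2.
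\end{proof}

\begin{lemma}\label{frattini}
Let $T'\to T$ be an equivariant map of compact Hausdorff $G$-spaces. Suppose that for each $q$-element, all its fixed points in $T'$ have the same image in $T$. If a $q$-Sylow subgroup $Q$ fixes a point of $T'$, then $G$ fixes the image $\tau$ of that point.
\end{lemma}
\begin{proof}
Let $U\subseteq G$ be open and normal. Then $Q\cap U$ is a non-trivial Sylow subgroup of $U$. Its normalizer permutes its fixed points in $T'$, and therefore fixes $\tau$. By the Frattini argument this normalizer maps onto $G/U$. So the closed stabilizer of $\tau$ is dense in $G$.
\end{proof}

\subsection{Existence and rationality}
The next lemma is the index argument of [St], which also underlies [PS].

\begin{lemma}\label{exist}
Let $X$ have genus $>1$, and let $s$ be a section for $M[\ell][\ell]$. Then each $\ell$-Sylow subgroup of $G$ fixes a point of $T_{M[\ell]}$.
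\end{lemma}
\begin{proof}
The maximal abelian \'etale covers of exponent $\ell^n$, $n\ge1$, of the invariant covers in $M$ are cofinal in $M[\ell]$. They have genus $\equiv1$ modulo $\ell$. Let $Y$ be the neighbourhood given by one of them.

The geometrically abelian pro-$\ell$ fundamental group of $Y$ has a section. So $\Pic^1_Y$ is divisible by all powers of $\ell$ in $H^1(K,\Jac Y)$ (cf.\ [HS]). The $\ell$-primary part of this group is finite by Tate duality. Thus the period is prime to $\ell$, and by Fact \ref{li}.3 so is the index. Hence each $\ell$-Sylow subgroup fixes a point of $Y(\Kb)$. Now use compactness.
\end{proof}

\begin{proposition}\label{rigid}
Let $X$ have genus $>1$, and let $s$ be a section for $M\supseteq M_6$. Then every $G$-fixed point of $T_M$ has type 1.
\end{proposition}
\begin{proof}
We may assume $M=M_6$ and $\mu_p\subseteq K$. A fixed point of another type gives an absolute value $w$ on $M_6$. Extend it to $\overline F$, and denote henselizations by a superscript $h$. Then $s$ maps $G$ into $\Gal(M_6^h/F^h)$.

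An element of a field with an absolute value as here is a $p$-th power in the henselization if it is one in the completion. So by Proposition \ref{roots}, the elements of $F$ are $p$-th powers in $M_5^h$, and those of $M_5$ are $p$-th powers in $M_6^h$. Since $M_5$ is dense in $M_5^h$, we get $F'\subseteq M_5^h$ and $F''\subseteq M_6^h$.

Thus $s$ induces a map $G\to\Gal(F''/F)$. It factors through a section on $\Gal(K''/K)$, and its image lies in the decomposition group of $w$. This was excluded after Fact \ref{pop}.
\end{proof}

\section{The cohomology of neighbourhoods}\label{coh}
Let $s$ be a section for a tower $M$, and let $\YY$ be the inverse limit of its neighbourhoods $Y$. Thus $\Pic\YY=\varinjlim\Pic Y$. Divisibility of this group is closely related to Sa\"{\i}di's notion of a good section ([Sa1]).

In this section we use the $K$-analytic spaces $Y_K\an=Y\an/G$. For $\tau\in T_M$, let $\kappa_\tau$ be the union over $Y$ of the completed residue fields of the images of $\tau$ in $Y_K\an$. It is a henselian field, and $\Gal(\kappa_\tau\Kb/\kappa_\tau)$ is the stabilizer $G_\tau$.

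\begin{lemma}\label{pic}
Let $X$ have genus $>1$, let $M\supseteq M_5$ and $q\in\Sigma$. If no $q$-element fixes a point of type 2 in $T_M$, then $\Pic\YY$ is $q$-divisible.
\end{lemma}
\begin{proof}
The group $\Pic Y$ is generated by the closed points $z$ at which $Y\to X$ is \'etale. For such a point choose $t\in F$ with a simple zero at $z$. Let $D\subseteq Y_K\an$ be the image of an open disc around a geometric point above $z$. Choose the disc so small that $t$ has no other zero or pole in $D$, and with a single boundary point, of type 2. Let $\eta$ be the boundary point of $D$.

For any small open set $O\ni\eta$, the bundle $\mathcal O(z)$ is trivial on $D\cup O$ and on $(Y_K\an\setminus D)\cup O$. These two open sets meet in $O$, and the transition function is $t$.

Let $\tau\in T_M$ lie above $\eta$. By Proposition \ref{roots}, $t$ is a $q$-th power in the completion of $\kappa_\tau\Kb$, hence in $\kappa_\tau\Kb$. As $G_\tau$ has order prime to $q$, it is a $q$-th power in $\kappa_\tau$. By compactness there is a neighbourhood $Y'\to Y$ on which $t$ has a $q$-th root at all points above $\eta$. It then has one above $O$, if $O$ is small. Gluing with this root and applying GAGA, we obtain a $q$-th root of the pullback of $\mathcal O(z)$.
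\end{proof}

\begin{proposition}\label{sylow}
If $\Pic\YY$ is $q$-divisible and $s$ lifts to $M[q]$, then each $q$-Sylow subgroup of $G$ fixes a point of $T_M$.
\end{proposition}
\begin{proof}
For a neighbourhood $Y$, the kernel of $H^2(K,\mu_q)\to H^2(Y,\mu_q)$ is the image of the transgression from $H^1(Y_{\Kb},\mu_q)^G$. This transgression can be computed in the geometrically abelian pro-$q$ fundamental group, which has a section. So the kernel is zero.

Suppose $\beta\in\Br(K)[q]$ dies in $\Br Y$. Then its class in $H^2(Y,\mu_q)$ comes from $\Pic(Y)/q$, so it dies on a further neighbourhood. Hence $\beta=0$. By Fact \ref{li}.1, all neighbourhoods have index prime to $q$. We conclude by compactness, as in Lemma \ref{exist}.
\end{proof}

\begin{proposition}\label{top}
Suppose that $\Pic\YY$ is $q$-divisible and that $G$ fixes a point $\tilde x\in T_M$ above $x\in X(K)$. Suppose that for every $\tau\ne\tilde x$ in $T_M$, one of the following holds:
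\begin{itemize}
\item[(a)] $G_\tau$ has order prime to $q$;
\item[(b)] $\tau$ lies above $x$, and $G_\tau$ has index divisible by $q^\infty$.
\end{itemize}
Then $H^1(G,A)=0$ for $A=\Gal(M[q]/M)$, and every lift of $s$ to $M[q]$ is geometric.
\end{proposition}
\begin{proof}
Let $Y$ be a neighbourhood, and let $\alpha\in\Br Y$ be a $q$-primary class which vanishes at the image of $\tilde x$ in $Y(K)$. We claim that $\alpha$ vanishes over every $\kappa_\tau$. This is given for $\tau=\tilde x$. In case (a) it holds because $\Br Y_{\Kb}=0$. In case (b), $\kappa_\tau$ is algebraic over $K$ of degree divisible by $q^\infty$, so its Brauer group has no $q$-torsion.

A Brauer class which vanishes over the completed residue field of an analytic point vanishes near that point. By compactness, $\alpha$ vanishes at all analytic points of some neighbourhood $Y'$. By Fact \ref{li}.2 it is zero in $\Br Y'$.

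So the $q$-primary part of $\Br\YY$ comes from $K$. As $\Pic\YY$ is $q$-divisible, the Kummer sequence shows that $H^2(K,\mu_{q^\infty})\to H^2(\YY,\mu_{q^\infty})$ is surjective. Since $G$ has cohomological dimension $2$, the Hochschild--Serre spectral sequence embeds
$$H^1\bigl(G,H^1(\YY_{\Kb},\mu_{q^\infty})\bigr)=H^1\bigl(G,\operatorname{Hom}(A,\mu_{q^\infty})\bigr)$$
in the cokernel of this map. So this group is zero. By Tate's local duality, its Pontryagin dual is $H^1(G,A)$. Hence all lifts of $s$ are conjugate, and one of them is geometric by Observation \ref{obs}.2.
\end{proof}

\section{Geometric sections}
\subsection{The \'etale case}
\begin{proof}[Proof of Theorem \ref{main}]
Let $s$ be a section for $M[\ell][\ell]$. By Lemma \ref{exist}, an $\ell$-Sylow subgroup fixes a point of $T_{M[\ell]}$. By Proposition \ref{unique} and Lemma \ref{frattini}, its image $\tilde x\in T_M$ is fixed by $G$. By Proposition \ref{rigid}, $\tilde x$ lies above some $x\in X(K)$. By Observation \ref{obs}.2, $G$ fixes a point $\tilde x'\in T_{M[\ell]}$ above $\tilde x$.

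We check the hypotheses of Proposition \ref{top} for the tower $M[\ell]$ and the prime $\ell$. Every $\ell$-element fixes $\tilde x'$, so by Proposition \ref{unique} all its fixed points in $T_{M[\ell]}$ lie above $\tilde x$. This gives (a) outside the fibre of $\tilde x$. By Lemma \ref{pic} it also gives the divisibility of $\Pic\YY$. The remaining points of the fibre are the $a\tilde x'$ with $1\ne a\in\Gal(M[\ell]/M)$, and they satisfy (b) by Observation \ref{obs}.1.

Hence $s$ is geometric. We have also seen that all its fixed points lie above $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}.1]
Geometric sections lift by Observation \ref{obs}.2. Conversely, let $s$ be a section of $\Pi_{m+1}$. We have $M_6\subseteq M_{m-1}$ and $M_{m-1}[\ell][\ell]\subseteq M_{m+1}$. So by Theorem \ref{main}, $G$ fixes a point $\tilde x\in T_{m-1}$ above some $x\in X(K)$.

Let $q\in\Sigma$. As $M_5[q]\subseteq M_{m-1}$, Proposition \ref{unique} shows that every point of $T_m$ fixed by a $q$-element lies above $x$. By Lemma \ref{pic} and Proposition \ref{sylow}, a $q$-Sylow subgroup fixes a point $\tau_q\in T_m$. By Proposition \ref{unique} and Lemma \ref{frattini}, its image in $T_{m-1}$ is fixed by $G$.

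This image is $a\tilde x$ for a unique $a\in\Delta_{M_{m-1}}$, and $a$ centralizes $s(G)$. By Observation \ref{obs}.1, no layer $\Gal(M_{j+1}/M_j)$ has non-trivial invariants. So $a=1$, and $\tau_q$ lies above $\tilde x$ for all $q\in\Sigma$. By Observation \ref{obs}.2, $G$ fixes a point of $T_m$ above $\tilde x$.
\end{proof}

\subsection{The birational case}
\begin{proof}[Proof of Theorem \ref{bir}]
We begin with the tower $\Kb(X)$. Let $M$ be its maximal abelian pro-$p$ extension. Every closed point has ramification index $p^\infty$ in $M$. So, by Abhyankar's lemma, $M[p]$ is the maximal pro-$p$ metabelian extension of $\Kb(X)$.

Let $s$ be a section for $M[p]$, and form $\YY$ for the induced section for $M$. Each divisor on a neighbourhood becomes divisible by $p$ on a sufficiently ramified one. So $\Pic\YY$ is $p$-divisible. By Proposition \ref{sylow}, a $p$-Sylow subgroup fixes a point of $T_M$. Let $\xi\in X\an$ be its image.

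All fixed points in $T_M$ of a $p$-element $g$ have the same image in $X\an$. Otherwise take $f$ from Lemma \ref{kummer}. It has a $p$-th root in $M$, which $g$ multiplies by a constant, contrary to property 2. By Lemma \ref{frattini}, $G$ fixes $\xi$.

The fibre of $T_M$ over $\xi$ is a torsor under an abelian pro-$p$ group, and a $p$-Sylow subgroup has a fixed point in it. So $G$ fixes a point $\tilde x$ above $\xi$. Over $K(\mu_p)$ we have $F'\subseteq M$ and $F''\subseteq M[p]$. The consequence of Fact \ref{pop} therefore shows that $\xi$ has type 1. Thus $\xi=x\in X(K)$.

Condition (a) of Proposition \ref{top} now holds at all points not above $x$. The fibre above $x$ is the quotient of $\Delta_M$ by the inertia group of $x$. This quotient is the inverse limit of the $p$-adic Tate modules of the generalized Jacobians of $X$ with reduced modulus prime to $x$. The proof of Observation \ref{obs}.1 gives (b). So $s$ is geometric, and all its fixed points lie above $x$.

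Now let $N$ be the maximal pro-$p$ metabelian extension of an arbitrary tower, and $s$ a section for $N$. Then $N$ is the union of the maximal pro-$p$ metabelian extensions $N_Y$ of $\Kb(Y)$, where $Y$ runs through the neighbourhoods in that tower. By the case just treated, applied to $Y$, the group $G$ has a fixed point in each $T_{N_Y}$, and all its fixed points have type 1. Compactness gives a fixed point of type 1 in $T_N$.
\end{proof}

\subsection{Applications}
\begin{corollary}
Let $\mathcal C$ be a class of finite groups which is closed under subgroups, quotients and extensions, and contains $\Z/p$ and $\Z/\ell$. Let $U\subseteq X$ be a hyperbolic open subcurve. Then every section of the geometrically pro-$\mathcal C$ fundamental group of $U$ comes from a point of $U(K)$ or from a $K$-rational cusp.
\end{corollary}
\begin{proof}
Replace $X$ by a neighbourhood of genus $>1$, and take $\Sigma=\{p,\ell\}$. The pro-$\mathcal C$ tower $M$ contains $M_6$ and satisfies $M[\ell]=M$. Apply Theorem \ref{main}.
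\end{proof}

By [Ho], the second prime cannot be omitted.

\begin{corollary}
If the geometrically $8$-step solvable fundamental group of a smooth projective curve of genus $>1$ over a number field has a section, then the curve has points over all non-archimedean completions.
\end{corollary}
\begin{proof}
Restrict the section to a decomposition group and apply Theorem \ref{main}.
\end{proof}

\section{Non-geometric sections}
\subsection{One step is needed}
\begin{proof}[Proof of Theorem \ref{step}.2]
Let $s$ be a geometric section of $\Pi_m$, and put $N=M_{m-1}[p]$. The group $\Pi_m$ is the fibre product over $\Pi_{m-1}$ of the groups $\Pi_{M_{m-1}[q]}$, $q\in\Sigma$. So it suffices to find a non-geometric section for $N$ which agrees with $s$ on $M_{m-1}$.

Let $A$ be the $\ell$-part of $\Gal(M_{m-1}/M_{m-2})$. It is non-trivial, because $\pi_1(X_{\Kb})$ has a free pro-$\ell$ quotient of rank $2$. Put $B=\Gal(N/M_{m-1})$, and let $H\subseteq\Pi_N$ be the preimage of $A\rtimes s(G)$. Choose a subgroup $\tilde A\subseteq H$ mapping isomorphically to $A$.

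By coprimality $B=B^A\times[A,B]$. By the Frattini argument, the normalizer of $\tilde A$ in $H$ maps isomorphically to $H/[A,B]$. So there is a section $s'$ for $N$ which normalizes $\tilde A$ and is congruent to $s$ modulo $[A,B]$.

Choose a $p$-element $g$ which acts trivially on some non-trivial finite quotient of the $G$-module $A$. By coprimality, $s'(g)$ commutes with some $a\ne1$ in $\tilde A$. If $s'$ fixed a point $\tau\in T_N$ of type 1, then $s'(g)$ would fix both $\tau$ and $a\tau$. These have different images in $T_{m-1}$, which contradicts Proposition \ref{unique}.
\end{proof}

\begin{remark}\label{abelian}\rm
If $X(K)\neq\emptyset$, the maximal abelian pro-$p$ extension of $\Kb(X)$ does not have the section property. Its sections form a torsor under a group of cocycles. So we can form $s=s_1+s_2-s_3$ from sections at three distinct rational points $x_i$. It pulls back the Kummer class of a function $f$, invertible at the $x_i$, to $f(x_1)f(x_2)/f(x_3)$. Given $y\in X(K)$, choose $f$ whose value is not a $p$-th power at one $x_i\ne y$, and is $1$ at $y$ and at the other $x_i$. This shows that $s$ does not belong to $y$.
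\end{remark}

\subsection{One step is not enough at low levels}
\begin{proposition}\label{small}
Let $\Sigma$ be the set of all primes, let $X$ have genus $>1$ and good ordinary reduction, and let $m\in\{1,2,3\}$. After a finite extension of $K$, the group $\Pi_m$ has a non-geometric section which lifts to $\Pi_{m+1}$.
\end{proposition}
\begin{proof}
Let $\eta\in X\an$ correspond to the special fibre $X_k$, and put $J=\Jac X$. The primitive characters $\lambda$ of the formal torus $\widehat J$ give finitely many non-zero forms $d\lambda/\lambda$ on $X_k$. After enlarging $K$, choose $x\in X(K)$ whose reduction is not a zero of any of them. Map the residue disc $D$ of $x$ to $\widehat J$ by $x\mapsto0$. Then each $\lambda-1$ is a coordinate on $D$. Let $s$ be the section of $\pi_1(X)$ fixing a point $\tilde x$ above $x$.

{\bf Claim:} {\em $G$ fixes a point $\tilde\eta\in T_2$ above $\eta$, and the inertia group $I_K$ acts trivially on the residue field of $M_2$ at $\tilde\eta$.}

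The tower $M_1[p]$ is a pro-$p$ extension of the prime-to-$p$ part of $M_1$, whose covers are \'etale over the smooth model. Consider an \'etale Galois $p$-group cover of a curve with good reduction. By purity, a Galois subcover with trivial inertia along the special fibre is \'etale over the model. In particular, it is not split at the generic point of that fibre unless it is trivial. Every proper subgroup of a $p$-group lies in a proper normal subgroup. It follows that $T_{M_1[p]}$ has a single point above $\eta$. Its residue field is purely inseparable over that of the largest subtower which is \'etale over the model. So $s(I_K)$ acts trivially on it.

Next let $Y$ be the pullback of a multiplication map on $J$. Let $D_Y$ be the component above $D$ which contains the image of $\tilde x$. By the previous paragraph $D_Y$ has only one end. The group of $D_Y\to D$ is an abelian $p$-group. Its cyclic quotients give covers $y^{p^j}=\lambda$, and these are discs. Decomposing by characters, we get $H^1(D_Y,\mathbf F_q)=0$ for all $q\ne p$.

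So every invariant abelian \'etale cover of $Y$ of degree prime to $p$ splits over $D_Y$. The end of the sheet containing $\tilde x$ is a $G$-fixed tangent direction above $\eta$, at which the map of residue curves is unramified. The group $I_K$ acts by deck transformations fixing this direction, hence trivially. Combining the pro-$p$ part and the prime-to-$p$ part of $M_2/M_1$ proves the claim.

Let $E$ be the henselization of $M_{m-1}^{s(G)}$ at the image of $\tilde\eta$. In the absolute Galois group of its residue field, choose a lift $\sigma$ of the Frobenius of $K$. Let $E_\sigma/E$ be the unramified extension fixed by $\sigma$. By the claim, $G_{E_\sigma}\to G$ is onto. The field $\Kb E_\sigma$ has separably closed residue field and divisible value group, so the kernel is a pro-$p$ group. This kernel fixes $M_{m-1}$, and hence $M_{m-1}[\ell]$. We obtain a section for $M_{m-1}[\ell]$ which agrees with $s$ on $M_{m-1}$. Combine it with $s$ on the towers $M_{m-1}[q]$, $q\ne\ell$, to get a section $s_\sigma$ of $\Pi_m$.

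On a $q$-Sylow subgroup with $q\ne\ell$, the section $s_\sigma$ is conjugate to $s$. On an $\ell$-Sylow subgroup it is conjugate to the map given by an $\ell$-Sylow subgroup of $G_{E_\sigma}$. So on every Sylow subgroup it lifts to $\Pi_{m+1}$. Since $\Gal(M_{m+1}/M_m)$ is abelian, $s_\sigma$ itself lifts.

Let $\bar A\ne0$ be the $\ell$-part of the $m$-th layer of the derived series of $\pi_1(X_k)$. We may multiply $\sigma$ by any element of the $(m-1)$-st derived subgroup of the absolute Galois group of $k(X_k)$. This changes the image of $s_\sigma-s$ in $H^1(G,\bar A)$ by an arbitrary unramified class. For large $K$ there are non-zero unramified classes, so we can make this image non-zero.

Let $m=2$ or $3$. The section of $\Pi_1$ determines $x$, and $s(G)$ has trivial centralizer in $\Delta_{M_{m-1}}$. So every geometric section which agrees with $s$ on $M_{m-1}$ has class zero, and $s_\sigma$ is not geometric. For $m=1$, the $s_\sigma$ are the Kummer sections of the $\ell$-power torsion points of $J(K)$. These torsion points become Zariski dense as $K$ grows, so one of them does not lie on $X\subseteq J$.
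\end{proof}

\end{document}
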